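\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\rg}{\mathrm{rg}\,}
\renewcommand{\Re}{\mathrm{Re}\,}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[]{Uniqueness of co-dimension one stable blowup for supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing cubic wave equation in dimensions $5$ and $7$, and for the quadratic wave equation in dimensions $7$ and $9$, we classify the smooth self-similar solutions with at most one unstable direction. No symmetry is assumed. In the cubic case we require that the solution does not change sign on the light cone. Up to the symmetries of the equation only two solutions occur: the ODE blowup and the explicit solution which is conjectured to govern the threshold for blowup. All other self-similar singularities of this class are absent from generic one-parameter families of initial data.
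\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the semilinear wave equation
\begin{equation}\label{Eq:NLW}
(\partial_t^2-\Delta_x)u(t,x)=u(t,x)^p,\qquad x\in\R^d,
\end{equation}
for real-valued $u$ and
\[
(d,p)\in\{(5,3),\ (7,3),\ (7,2),\ (9,2)\}.
\]
Put $\alpha:=\frac{2}{p-1}$. The scaling $u\mapsto\mu^{-\alpha}u(t/\mu,x/\mu)$ singles out the Sobolev exponent $s_c=\frac d2-\alpha$. It equals $\frac32$ or $\frac52$, so all four problems are energy supercritical. Two radial self-similar solutions
\begin{equation}\label{Eq:SS}
u(t,x)=(T-t)^{-\alpha}\,U\big(\tfrac{x-x_0}{T-t}\big)
\end{equation}
are of particular importance. The first one is the ODE blowup, for which $U$ is the constant $c_p>0$ with $c_p^{p-1}=\alpha(\alpha+1)$. The second one was found by Glogi\'c and Sch\"orkhuber \cite{GS} for $p=3$, and by Csobo, Glogi\'c and Sch\"orkhuber \cite{CGS} for $p=2$. With $\rho=|\xi|$, its profile $U^*(\xi)$ is given in the four cases by
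\begin{equation}\label{Eq:Ustar}
\frac{4\sqrt2}{1+3\rho^2},\qquad \frac{4}{1+\rho^2},\qquad \frac{24(21-5\rho^2)}{(3+5\rho^2)^2},\qquad \frac{240(7-\rho^2)}{(7+5\rho^2)^2},
\end{equation}
respectively.

Simulations of the radial cubic equation in $d=5$ and $d=7$ show that $U^*$ appears when a one-parameter family of data is tuned to the boundary between dispersion and blowup \cite{GMS}. The same profile is expected to appear for every generic family. This \emph{universality} rests on two properties: $U^*$ should have a single unstable direction, and it should be the only solution that does. The first property is the subject of \cite{GS,CGS,CDGMS}. Here we establish the second one among self-similar solutions, without symmetry assumptions.

\subsection{The main result}
For $\beta\in\C$ define
\[
D_\beta:=-(\delta^{ij}-\xi^i\xi^j)\partial_i\partial_j+2(\beta+1)\xi^j\partial_j+\beta(\beta+1),
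\]
so that $(\partial_t^2-\Delta_x)\big(t^{-\beta}f(x/t)\big)=t^{-\beta-2}(D_\beta f)(x/t)$. A \emph{profile} is a real function $U\in C^\infty(\overline{\B^d})$ with
\begin{equation}\label{Eq:Profile}
D_\alpha U=U^p .
\end{equation}
Equivalently, $u_U(t,x):=t^{-\alpha}U(x/t)$ is a smooth solution of Eq.~\eqref{Eq:NLW} on the cone $\{|x|\le t,\ t>0\}$. Lorentz transformations preserving this cone act on profiles. Two profiles are \emph{equivalent} if they differ by such a transformation and, for $p=3$, possibly by a sign. If $p=2$, we call every profile \emph{admissible}. If $p=3$, we call $U$ admissible if it does not change sign on $\s^{d-1}$. In particular, all positive profiles and all radial profiles are admissible.

We say that $\la\in\C$ is an \emph{eigenvalue} of $U$ if there is a non-zero $f\in C^\infty(\overline{\B^d})$ with
\begin{equation}\label{Eq:Mode}
D_{\alpha+\la}f=Vf,\qquad V:=pU^{p-1}.
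\end{equation}
It describes a linear perturbation of \eqref{Eq:SS} of relative size $(T-t)^{-\la}$. Lorentz transformations give rise to $\la=0$ and translations to $\la=1$, so eigenvalues larger than one are genuine instabilities. We set
\[
\nu(U):=\text{number of real eigenvalues $\la>1$, counted with geometric multiplicity}.
\]
Eigenfunctions correspond to homogeneous solutions of the linearized wave equation on the cone. Hence equivalent profiles have the same $\nu$.

\begin{theorem}\label{Th:Main}
Let $U\neq0$ be an admissible profile with $\nu(U)\le1$. Then $U$ is equivalent to $c_p$ or to $U^*$.
\end{theorem}

This has a consequence for the Cauchy problem. Fix an integer $k\ge6$ and let
\[
\mc Y:=H^k\times H^{k-1}(\R^d),\qquad \mc H:=H^5\times H^4(\B^d).
\]
We say that $\mb f\in\mc Y$ develops a \emph{self-similar singularity} at $(T,x_0)$ if the solution with data $\mb f$ at $t=0$ exists in the backward light cone of $(T,x_0)$ and
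\begin{equation}\label{Eq:Rescaled}
\Big((T-t)^{\alpha}u\big(t,x_0+(T-t)\,\cdot\,\big),\ (T-t)^{\alpha+1}\partial_tu\big(t,x_0+(T-t)\,\cdot\,\big)\Big)
\end{equation}
converges in $\mc H$ to a non-zero limit as $t\to T^-$. The first component of the limit is then automatically a profile, see Lemma \ref{Le:Limit}.

\begin{theorem}\label{Th:Generic}
There is a residual set of curves $\gamma\in C^1([0,1],\mc Y)$ with the following property. If $\gamma(s)$ develops a self-similar singularity with profile $U$, for any $s\in[0,1]$ and at any point, then $\nu(U)\le1$. In particular, if $U$ is admissible, then it is equivalent to $c_p$ or to $U^*$.
\end{theorem}

We add several comments.\\

\noindent{\it 1. Universality.} The ODE blowup is stable \cite{ChaDon,CGS,Ost} and is therefore no candidate for a critical solution. By Theorem \ref{Th:Generic}, $U^*$ is the only other admissible profile that can be found by tuning one parameter. The theorem does exclude actual singularities. For $(d,p)=(5,3)$ and $(7,2)$ there are infinitely many radial profiles \cite{DaiDuy}, and every profile in a lower dimension gives rise to one in dimension $d$ which is constant in the additional variables.\\

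\noindent{\it 2. The spectral hypothesis.} Theorem \ref{Th:Main} assumes nothing about non-real eigenvalues or about eigenvalues in $(-\infty,1]$. It thus covers every admissible profile which is co-dimension one stable in the sense of \cite{GS}. Conversely, $\nu(c_p)=0$, and $\nu(U^*)=1$ was proved for $(d,p)=(7,3)$ in \cite{GS} and for $(d,p)=(9,2)$ in \cite{CGS}. Our proof does not use these spectral results, and it involves no computer algebra.\\

\noindent{\it 3. What remains open.} We do not prove that solutions on the threshold are asymptotically self-similar, nor that the stable manifold of $U^*$ separates dispersion from blowup. We also do not know whether the sign condition for $p=3$ can be dropped. It enters only in Lemma \ref{Le:Yamabe} and Lemma \ref{Le:Lower}.\\

\noindent{\it 4. The choice of $d$ and $p$.} We use that
\[
m:=s_c-\tfrac12=\tfrac{d-1}{2}-\alpha
\]
equals $1$ or $2$. In the first case Eq.~\eqref{Eq:Profile} restricts to an equation on the light cone. In the second case the same is true for Eq.~\eqref{Eq:Mode} at $\la=1$. For $p\in\{2,3\}$ this leads to the four pairs above.

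\subsection{Formulation in similarity coordinates}\label{Sec:Sim}
Let $\tau=-\log(T-t)+\log T$ and denote the pair \eqref{Eq:Rescaled} by $\Psi(\tau)$. Then Eq.~\eqref{Eq:NLW} reads
\begin{equation}\label{Eq:Evol}
\partial_\tau\Psi=\mb L\Psi+\mb N(\Psi),\qquad \Psi(0)=\mc R(\mb f,z),\qquad z:=(T,x_0),
\end{equation}
where
\[
\mb L\mb h=\begin{pmatrix}-\xi^j\partial_jh_1-\alpha h_1+h_2\\ \Delta h_1-\xi^j\partial_jh_2-(\alpha+1)h_2\end{pmatrix},\quad
\mb N(\mb h)=\begin{pmatrix}0\\ h_1^p\end{pmatrix},\quad
\mc R(\mb f,z)=\begin{pmatrix}T^\alpha f_1(T\cdot+x_0)\\ T^{\alpha+1}f_2(T\cdot+x_0)\end{pmatrix}.
\]
A solution in the backward light cone is understood as a solution $\Psi\in C([0,\infty),\mc H)$ of the associated Duhamel equation. A profile $U$ corresponds to the static solution $\mb U=(U,\alpha U+\xi^j\partial_jU)$. Theorem \ref{Th:Generic} follows from the next statement, which says that the profiles with $\nu\ge2$ attract only a set of co-dimension at least two.

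\begin{proposition}\label{Prop:Codim2}
The set of all $\mb f\in\mc Y$ that develop a self-similar singularity with $\nu(U)\geq2$ is contained in a countable union of closed sets of the form
\begin{equation}\label{Eq:Graph}
\{\mb y+\Gamma(\mb y,z):(\mb y,z)\in\mc A\}.
\end{equation}
Here $\mc Y=\mc Y'\oplus\mc F$ with $\mc Y'$ closed and $d+3\le\dim\mc F<\infty$, $\mc A\subset\mc Y'\times\R^{1+d}$, and $\Gamma:\mc A\to\mc F$ is Lipschitz continuous.
\end{proposition}

\subsection{Discussion of related results}
Universality at the threshold for singularity formation was discovered by Choptuik \cite{Cho} in gravitational collapse. For the supercritical focusing wave equation, a self-similar critical solution was observed numerically by Bizo\'n, Chmaj and Tabor \cite{BCT} and by Glogi\'c, Maliborski and Sch\"orkhuber \cite{GMS}. A conjecture on the role of $U^*$ is formulated by Kadar and Li \cite{KL}. The rigorous results \cite{GS,CGS,CDGMS} concern a neighborhood of $U^*$. Other profiles have been studied in the radial class by ODE methods, see Kycia \cite{Kyc} and Dai and Duyckaerts \cite{DaiDuy}. We are not aware of an earlier classification of non-radial profiles for these equations. One obstacle is that no Lyapunov functional is known in this range, and another is that the linearized operator is not self-adjoint.

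The closest results come from parabolic and elliptic problems. Colding and Minicozzi \cite{CM} classified the stable self-shrinkers of mean curvature flow. Related characterizations of the constant profile of the semilinear heat equation are due to Choi and Huang \cite{CH} and to Wang, Wei and Wu \cite{WWW}. These results concern profiles with no unstable direction. Theorem \ref{Th:Main} treats the next level, and in this it resembles Urbano's characterization of the Clifford torus by its index \cite{Urb}.

Several of our tools are classical. We use the conformal balancing argument of Hersch \cite{Her}, see also Li and Yau \cite{LY}, and Obata's theorem \cite{Oba}. That the wave operator induces the conformal Laplacian on the light cone is well known, see \cite{GJMS}. Weights of the type used in Section \ref{Sec:Spectral} appear in the work of Merle and Zaag \cite{MZ}. The symmetry $\la\mapsto2m-\la$ of Eq.~\eqref{Eq:Mode}, and its use to produce an unstable mode from a translation mode, can be found in \cite{BBM,GMS}, see also \cite{Biz}. Angular derivatives are used as in Aftalion and Pacella \cite{AP}, and the shooting argument in Section \ref{Sec:ODE} is in the tradition of Coffman \cite{Cof}.

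\subsection{Overview of the paper}
In Section \ref{Sec:Spectral} we regard Eq.~\eqref{Eq:Mode}, for real $\la>m-1$, as the zero eigenvalue problem for a family of self-adjoint operators. A negative direction of any member of the family forces an eigenvalue of $U$.

Section \ref{Sec:Cone} contains the main step. We show that $\nu(U)\le1$ forces the trace of $U$ on $\s^{d-1}$ to be constant in a suitable Lorentz frame. For $m=2$, the quadratic forms concentrate on the sphere as $\la\to1^+$ and converge to the form of a conformally covariant Schr\"odinger operator $L$. This operator has at most one negative eigenvalue $-\kappa$, and balancing gives a frame in which $\kappa\le d-1$. We then prove the opposite inequality $\kappa\ge d-1$ in every frame, with equality only for a constant trace.

In Section \ref{Sec:Interior} we recover $U$ from its trace and prove Theorem \ref{Th:Main}. Sections \ref{Sec:Semigroup} and \ref{Sec:Nonlinear} contain the proofs of Proposition \ref{Prop:Codim2} and Theorem \ref{Th:Generic}.

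\subsection{Notation and Conventions}
Repeated latin indices are summed from $1$ to $d$. We abbreviate $\B:=\B^d$, $\s:=\s^{d-1}$ and $n:=d-1$. Points of $\s$ are denoted by $\omega$. The symbols $\nabla_\s$, $\Delta_\s$ and $\int_\s$ refer to the round metric. Boldface letters stand for pairs of functions and operators acting on them. Lorentz transformations are always assumed to preserve the direction of time. We set
\[
b_\la:=(\alpha+\la)(\alpha+\la+1),
\]
and note that $p=\frac{\alpha+2}{\alpha}$, $n=2\alpha+2m$ and $pc_p^{p-1}=b_1$.

\section{The spectral problem for real eigenvalues}\label{Sec:Spectral}

Throughout this section $U$ is a fixed profile and $V=pU^{p-1}$.

\subsection{Basic identities}
Differentiating $u_U$ with respect to $t$ and $x^j$ shows that
\begin{equation}\label{Eq:Translation}
g_0:=-\alpha U-\xi^j\partial_jU,\qquad g_j:=\partial_jU,\quad j=1,\dots,d,
\end{equation}
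solve Eq.~\eqref{Eq:Mode} with $\la=1$. In polar coordinates,
\[
D_\beta=-(1-\rho^2)\partial_\rho^2-\tfrac{d-1}{\rho}\partial_\rho+2(\beta+1)\rho\partial_\rho-\tfrac1{\rho^2}\Delta_\s+\beta(\beta+1).
\]
Hence every $f\in C^\infty(\overline\B)$ satisfies
\begin{equation}\label{Eq:Boundary}
D_{\alpha+\la}f=2(\la+1-m)\partial_\rho f-\Delta_\s f+b_\la f\qquad\text{on }\s .
\end{equation}
Next, let $h\in C^\infty(\overline\B)$ and let $m-\la$ be a positive integer. Then
\begin{equation}\label{Eq:Conj}
D_{\alpha+\la}\big((1-|\xi|^2)^{m-\la}h\big)=(1-|\xi|^2)^{m-\la}D_{\alpha+2m-\la}h .
\end{equation}
To see this, put $\Box=\partial_t^2-\Delta_x$, $y=t^2-|x|^2$ and $H=t^{-\beta}h(x/t)$. We have
\[
\Box(y^jH)=y^j\Box H+2j(2j+d-1-2\beta)y^{j-1}H,
\]
and the last term vanishes for $j=m-\la$ and $\beta=\alpha+2m-\la$.

\subsection{A family of self-adjoint operators}
For $\la>m-1$ the weight $w_\la(\xi):=(1-|\xi|^2)^{\la-m}$ is integrable. For Lipschitz functions $f,g$ on $\overline\B$ we define
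\[
q_\la(f,g):=\int_\B w_\la\Big[\nabla f\cdot\nabla g-(\xi\cdot\nabla f)(\xi\cdot\nabla g)+(b_\la-V)fg\Big]d\xi,
\]
and $q_\la(f):=q_\la(f,f)$. If $f$ is smooth, an integration by parts gives
\begin{equation}\label{Eq:Green}
q_\la(f,g)=\int_\B w_\la\,g\,(D_{\alpha+\la}-V)f\,d\xi .
\end{equation}
There is no boundary term since $(1-\rho^2)w_\la\to0$ as $\rho\to1$.

The operator $J_\la:=D_{\alpha+\la}-b_\la$ is thus symmetric in $L^2(w_\la)$, and it preserves the polynomials of degree at most $j$. Let $\Pi_j$ be the orthogonal projection onto these polynomials. Looking at the terms of top degree, we find that $J_\la$ acts on the range of $\Pi_j-\Pi_{j-1}$ as multiplication by
\begin{equation}\label{Eq:Jacobi}
j(j+2\alpha+2\la+1)\ \ge\ j^2 .
\end{equation}
Therefore the closure of $J_\la$ is self-adjoint with compact resolvent, and so is
\[
A_\la:=J_\la+b_\la-V.
\]
By approximation, the domain of $A_\la$ contains $C^\infty(\overline\B)$, and its form domain contains the Lipschitz functions, on which its form is $q_\la$. We denote its eigenvalues by $\mu_1(\la)\le\mu_2(\la)\le\dots$.

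\begin{lemma}\label{Le:Flow}
The eigenfunctions of $A_\la$ belong to $C^\infty(\overline\B)$. Each $\mu_i$ is continuous on $(m-1,\infty)$ and positive for large $\la$. If $\mu_i(\la_0)\le0$, then $U$ has at least $i$ eigenvalues in $[\la_0,\infty)$, counted with geometric multiplicity.
\end{lemma}

\begin{proof}
Norms in this proof are taken in $L^2(w_\la)$. An eigenfunction satisfies $J_\la f=\tilde Vf$ with $\tilde V\in C^\infty(\overline\B)$. Put $e_j(f):=\|f-\Pi_jf\|$. There are polynomials $\tilde V_j$ of degree $j$ such that $\ve_j:=\|\tilde V-\tilde V_j\|_\infty$ decays faster than any power of $j$. Comparing $\tilde Vf$ with $\tilde V_j\Pi_jf$ and using \eqref{Eq:Jacobi}, we get
\[
e_{2j}(f)\le j^{-2}e_{2j}(\tilde Vf)\le j^{-2}\big(\|\tilde V\|_\infty\,e_j(f)+\ve_j\|f\|\big).
\]
By iteration, $e_j(f)$ decays faster than any power of $j$. By \eqref{Eq:Nikolskii} the series $\sum_j(\Pi_j-\Pi_{j-1})f$ converges in $C^\infty(\overline\B)$.

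Let $\mu_i^K(\la)\ge\mu_i(\la)$ be the $i$-th min-max value of $q_\la$ on the polynomials of degree at most $K$. It is continuous in $\la$ and non-increasing in $K$. With $C=\|V\|_\infty$, $f'=\Pi_Kf$ and $f''=f-f'$ we have
\[
q_\la(f)\ge q_\la(f')-\tfrac CK\|f'\|^2+(K^2-C-CK)\|f''\|^2 .
\]
Hence $\mu_i\ge\min\{\mu_i^K-\frac CK,\ K^2-C-CK\}$. So $\mu_i^K\to\mu_i$ locally uniformly, and $\mu_i$ is continuous. Also, $\mu_1(\la)\ge b_\la-C$.

If $\mu_i(\la_0)\le0$, each of $\mu_1,\dots,\mu_i$ has a zero in $[\la_0,\infty)$. If $r$ of them vanish at the same $\la$, then $\dim\ker A_\la\ge r$. Since $\ker A_\la$ consists of smooth solutions of Eq.~\eqref{Eq:Mode}, the last claim follows.
\end{proof}

\begin{corollary}\label{Cor:Index}
Assume that $\nu(U)\le1$.
\begin{itemize}
\item[(a)] $\mu_2(\la)>0$ for all $\la>1$.
\item[(b)] A real eigenfunction of $U$ with eigenvalue $\la>1$ does not change sign.
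\item[(c)] If $\la_*>1$ is an eigenvalue of $U$, then $q_\la$ is positive definite for all $\la>\la_*$.
\end{itemize}
\end{corollary}

\begin{proof}
Parts (a) and (c) are immediate from Lemma \ref{Le:Flow}. If an eigenfunction $f$ changes sign, then by \eqref{Eq:Green} the form $q_\la$ vanishes on the two-dimensional space spanned by the positive and the negative part of $f$. This gives $\mu_2(\la)\le0$, contrary to (a).
\end{proof}

\section{Rigidity on the light cone}\label{Sec:Cone}

Let $\phi:=U|_\s$ be the trace of $U$. If $p=3$ and $U$ is admissible, we may and do assume that $\phi\ge0$. This section proves the following result.

\begin{proposition}\label{Prop:Trace}
Let $U$ be admissible with $\nu(U)\le1$. Then $U$ is equivalent to a profile with constant trace. If $m=1$, the constant is $0$ or $c_p$. If $m=2$, it is $0$, $c_p$ or $c_*$, where $c_*>0$ and $c_*^{p-1}=\alpha(\alpha+3)$.
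\end{proposition}

For $a\in\R^d$ put $\ell_a(\omega):=\sqrt{1+|a|^2}-a\cdot\omega$. Given a Lorentz transformation $\Lambda$, we can write
\[
\Lambda^{-1}(1,\omega)=\ell_a(\omega)\big(1,\Theta(\omega)\big),
\]
where $\Theta$ is a conformal diffeomorphism of $\s$ with conformal factor $\ell_a^{-1}$. Every $a$ occurs in this way. The trace $\tilde\phi$ of the profile of $u_U\circ\Lambda$ is determined by
\begin{equation}\label{Eq:TraceLorentz}
\phi=\ell_a^{-\alpha}\,\tilde\phi\circ\Theta .
\end{equation}
In particular, if $\phi$ is a multiple of $\ell_a^{-\alpha}$, then $\tilde\phi$ is constant.

\subsection{The case $m=1$}

\begin{lemma}\label{Le:Yamabe}
Proposition \ref{Prop:Trace} holds for $m=1$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Boundary} with $\la=0$,
\[
-\Delta_\s\phi+\alpha(\alpha+1)\phi=\phi^p .
\]
Since $n=2\alpha+2$, we have $\alpha(\alpha+1)=\frac{n(n-2)}4$ and $p=\frac{n+2}{n-2}$. For $p=2$ the right hand side is non-negative, so $\phi\ge0$ by the maximum principle. For $p=3$ this is our assumption. By the strong maximum principle, $\phi=0$ or $\phi>0$. In the second case $\phi=c_p\ell_a^{-\alpha}$ by Theorem \ref{Th:Obata}.
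\end{proof}

\subsection{The case $m=2$}
Now $n=2\alpha+4$ and $b_1=\frac{n(n-2)}4$. We define
\[
L:=-\Delta_\s+b_1-p\phi^{p-1},\qquad Q(f):=\int_\s fLf,\qquad \psi:=g_0|_\s .
\]
By \eqref{Eq:Boundary} with $\la=1$, the traces of $g_0,\dots,g_d$ lie in $\ker L$. We also use \eqref{Eq:Boundary} with $\la=0$ and insert $\partial_\rho U=-\psi-\alpha\phi$. This gives
\begin{equation}\label{Eq:System}
-\Delta_\s\phi+\alpha(\alpha+3)\phi-\phi^p=-2\psi,\qquad L\psi=0 .
\end{equation}

\begin{lemma}\label{Le:IndexL}
If $\nu(U)\le1$, then $L$ has at most one negative eigenvalue.
\end{lemma}

\begin{proof}
As $\la\to1^+$, the measure $2(\la-1)w_\la\,d\xi$ converges weakly to the surface measure of $\s$. On $\s$ we have $|\nabla f|^2-(\xi\cdot\nabla f)^2=|\nabla_\s f|^2$. Therefore
\[
2(\la-1)\,q_\la(f)\to Q(f|_\s)\qquad\text{for all }f\in C^\infty(\overline\B).
\]
Suppose that $Q$ is negative definite on a two-dimensional space of smooth functions. Extend a basis smoothly to $\overline\B$. Then $q_\la$ is negative definite on the span of the extensions for $\la$ close to $1$, which contradicts Corollary \ref{Cor:Index}(a).
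\end{proof}

We first deal with the case without a negative eigenvalue.

\begin{lemma}\label{Le:Nonneg}
If $L\ge0$, then $\phi$ is a multiple of some $\ell_a^{-\alpha}$.
\end{lemma}

\begin{proof}
The kernel of $L$ is contained in the span of a positive ground state $\chi$. Hence there are constants $r_0,\dots,r_d$ with $g_\mu|_\s=r_\mu\chi$. Put $\ell(\omega):=r_0+r_j\omega^j$. By \eqref{Eq:Translation},
\[
-\alpha\phi=\ell\chi,\qquad \nabla_\s\phi=\chi\nabla_\s\ell .
\]
It follows that $\ell\nabla_\s\chi+(\alpha+1)\chi\nabla_\s\ell=0$, so $\ell^{\alpha+1}\chi$ is constant. If the constant is zero, then $\phi=0$. Otherwise $\ell$ has no zero on $\s$. It is then a multiple of some $\ell_a$, and $\phi$ is a multiple of $\ell^{-\alpha}$.
\end{proof}

For the next two lemmas assume that the lowest eigenvalue $-\kappa$ of $L$ is negative, and let $\chi>0$ be a corresponding eigenfunction.

\begin{lemma}\label{Le:Upper}
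If $L$ has exactly one negative eigenvalue, then $U$ can be replaced by a Lorentz transform for which $0<\kappa\le n$.
\end{lemma}

\begin{proof}
Let $\tilde\phi$ be as in \eqref{Eq:TraceLorentz}, let $\tilde Q$ be the corresponding form, and put $f=\ell_a^{-\alpha-1}\tilde f\circ\Theta$. Note that $\alpha+1=\frac{n-2}2$ and $\alpha(p-1)=2$. The conformal covariance of $-\Delta_\s+\frac{n(n-2)}{4}$ gives
\[
Q(f)=\tilde Q(\tilde f),\qquad \int_\s f^2\ell_a^{-2}=\int_\s\tilde f^2 .
\]
So the transformed operator has exactly one negative eigenvalue as well, namely $-\kappa(a)$ with
\[
\kappa(a):=\sup_{f\ne0}\frac{-Q(f)}{\int_\s f^2\ell_a^{-2}}>0 .
\]
This is a simple eigenvalue of the problem $Lf=-\kappa(a)\ell_a^{-2}f$, and hence a smooth function of $a$.

As $|a|\to\infty$, the function $\ell_a^{-2}$ tends to zero uniformly outside of any cap of fixed radius around $a/|a|$. Moreover, $\int_\s\ell_a^{-n}=|\s|$ and $n>2$. By H\"older's inequality, $\int_\s\ell_a^{-2}\to0$. Testing with $f=\chi$ shows that $\kappa(a)\to\infty$. Thus $\kappa(\cdot)$ attains its minimum, and after a Lorentz transformation it does so at $a=0$. First order perturbation theory yields
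\[
0=\partial_{a^i}\kappa(0)=-2\kappa\,\frac{\int_\s\omega^i\chi^2}{\int_\s\chi^2},\qquad i=1,\dots,d .
\]
So $\omega^i\chi$ is orthogonal to $\chi$, and $Q(\omega^i\chi)\ge0$. Since $\sum_i(\omega^i)^2=1$ and $\sum_i|\nabla_\s\omega^i|^2=n$, we obtain
\[
0\le\sum_{i=1}^dQ(\omega^i\chi)=\sum_{i=1}^d\int_\s\Big((\omega^i)^2\chi L\chi+\chi^2|\nabla_\s\omega^i|^2\Big)=(n-\kappa)\int_\s\chi^2 .\qedhere
\]
\end{proof}

The reverse inequality is a consequence of Eq.~\eqref{Eq:System}.

\begin{lemma}\label{Le:Lower}
If $U$ is admissible and $\kappa>0$, then $\kappa\ge n$. Equality is possible only if $\phi$ is constant.
\end{lemma}

\begin{proof}
Normalize $\int_\s\chi=1$ and write $\langle f\rangle:=\int_\s f\chi$. Then $\langle Lf\rangle=-\kappa\langle f\rangle$ for every smooth $f$. We apply this to $f=\psi$, $f=1$ and $f=\phi$. By \eqref{Eq:System} and $b_1-\alpha(\alpha+3)=2$,
\[
L\psi=0,\qquad L1=b_1-p\phi^{p-1},\qquad L\phi=-2\psi+2\phi-(p-1)\phi^p .
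\]
The first identity gives $\langle\psi\rangle=0$, because $\kappa\neq0$. The other two then give
\begin{equation}\label{Eq:Moments}
\langle\phi^{p-1}\rangle=\alpha(\alpha+1)+\frac{2\alpha\kappa}{n},\qquad \langle\phi^p\rangle=\alpha\Big(1+\frac\kappa2\Big)\langle\phi\rangle .
\end{equation}
Using $n-4=2\alpha$, we arrive at
\begin{align*}
\alpha^2\langle\phi\rangle\Big(\frac\kappa n-1\Big)&=\langle\phi^p\rangle-\langle\phi\rangle\langle\phi^{p-1}\rangle\\
&=\frac12\int_\s\int_\s\big(\phi(\omega)-\phi(\omega')\big)\big(\phi(\omega)^{p-1}-\phi(\omega')^{p-1}\big)\chi(\omega)\chi(\omega') .
\end{align*}
For $p=2$ the integrand is non-negative, and $\langle\phi\rangle>0$ by \eqref{Eq:Moments}. For $p=3$ the integrand is non-negative because $\phi\ge0$, and $\langle\phi\rangle>0$ because $\phi\ne0$ by \eqref{Eq:Moments}. In both cases the integrand vanishes identically only if $\phi$ is constant.
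\end{proof}

\subsubsection*{Proof of Proposition \ref{Prop:Trace} for $m=2$}
By Lemmas \ref{Le:IndexL}--\ref{Le:Lower}, the trace is constant after a Lorentz transformation. Then Eq.~\eqref{Eq:System} becomes
\begin{equation}\label{Eq:Constants}
2\psi=\phi\big(\phi^{p-1}-\alpha(\alpha+3)\big),\qquad (b_1-p\phi^{p-1})\psi=0 .
\end{equation}
Hence $\phi\in\{0,c_p,c_*\}$. \qed

\section{Rigidity in the interior}\label{Sec:Interior}

\subsection{The case $m=2$}
Here $(d,p)$ is $(7,3)$ or $(9,2)$, and $c_*$ equals $4$ or $10$. By \eqref{Eq:Ustar}, this is the trace of $U^*$. We write $q^U_\la$ to indicate the profile.

\begin{lemma}\label{Le:Models}
For $W\in\{0,c_p,U^*\}$ the form $q_4^W$ is positive definite on $C^\infty(\overline\B)$.
\end{lemma}

\begin{proof}
For the constants this follows from $b_4>b_1$. For $W=U^*$, a differentiation shows that $g_0$ is a non-zero multiple of $(1-\rho^2)h$, where
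\[
h=(1+\rho^2)^{-2}\quad\text{if }p=3,\qquad h=(7+5\rho^2)^{-3}\quad\text{if }p=2 .
\]
By \eqref{Eq:Conj} with $\la=1$ we have $D_{\alpha+3}h=Vh$. Since $\rho\partial_\rho h\ge-3h$ on $\overline\B$,
\[
(D_{\alpha+4}-V)h=2\rho\partial_\rho h+2(\alpha+4)h>0 .
\]
Every smooth function can be written as $h\eta$, and \eqref{Eq:Green} gives
\[
q_4^W(h\eta)=\int_\B w_4\Big[h^2\big(|\nabla\eta|^2-(\xi\cdot\nabla\eta)^2\big)+\eta^2h\,(D_{\alpha+4}-V)h\Big]d\xi .
\]
This is positive unless $\eta=0$.
\end{proof}

\begin{proposition}\label{Prop:m2}
Let $m=2$ and $\nu(U)\le1$. If the trace of $U$ is $0$, $c_p$ or $c_*$, then $U$ is $0$, $c_p$ or $U^*$, respectively.
\end{proposition}

\begin{proof}
Let $W\in\{0,c_p,U^*\}$ have the same trace as $U$. If $U$ is constant, then $U=W$ by Eq.~\eqref{Eq:Profile}. Assume that it is not. We claim that one of $g_0,\dots,g_d$ is non-zero and vanishes on $\s$.

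If $\phi\in\{0,c_p\}$, then $\psi=-\alpha\phi$ by \eqref{Eq:Constants}. So $\nabla U=0$ on $\s$, and we can take a suitable $g_j$. If $\phi=c_*$, then $\psi=0$, and we take $g_0$. It is non-zero, since otherwise $\rho^\alpha U$ would be constant along rays and $U$ would vanish.

Dividing this function by $1-|\xi|^2$ and using \eqref{Eq:Conj}, we see that $3$ is an eigenvalue of $U$. By Corollary \ref{Cor:Index}(c), $q_4^U$ is positive definite.

By \eqref{Eq:Boundary} with $\la=0$, the trace of a profile determines its normal derivative. Hence $U-W=(1-|\xi|^2)^2h$ with $h\in C^\infty(\overline\B)$. Subtracting the two profile equations and using \eqref{Eq:Conj}, we get
\[
D_{\alpha+4}h=\tilde Vh,\qquad \tilde V:=\begin{cases}U+W,&p=2,\\ U^2+UW+W^2,&p=3.\end{cases}
\]
In both cases $\tilde V\le\frac p2(U^{p-1}+W^{p-1})$. By \eqref{Eq:Green},
\[
q_4^U(h)+q_4^W(h)=\int_\B w_4\big(2\tilde V-pU^{p-1}-pW^{p-1}\big)h^2\,d\xi\le0 .
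\]
Together with Lemma \ref{Le:Models} this gives $h=0$.
\end{proof}

\subsection{The case $m=1$}\label{Sec:ODE}
Here $(d,p)$ is $(5,3)$ or $(7,2)$.

\begin{lemma}\label{Le:Radial}
If $\nu(U)\le1$ and the trace of $U$ is constant, then $U$ is radial and $g_0$ vanishes on at most one sphere $\{|\xi|=\rho\}$, $0<\rho<1$, unless $U=0$.
\end{lemma}

\begin{proof}
The function $\xi^i\partial_jU-\xi^j\partial_iU$ solves Eq.~\eqref{Eq:Mode} with $\la=0$ and vanishes on $\s$. Write it as $(1-|\xi|^2)h$. By \eqref{Eq:Conj}, $h$ solves Eq.~\eqref{Eq:Mode} with $\la=2$. Its spherical means vanish, so $h=0$ by Corollary \ref{Cor:Index}(b). Thus $U$ is radial.

Let $U\ne0$. Then $g_0$ is a non-trivial solution of a linear second order ODE in $\rho$. Suppose that it vanishes at $0<\rho_1<\rho_2<1$. By \eqref{Eq:Green}, $q_1$ vanishes on the span of the restrictions of $g_0$ to $\{\rho<\rho_1\}$ and to $\{\rho_1<\rho<\rho_2\}$, extended by zero. Choose $f\ne0$ in this span orthogonal to a first eigenfunction of $A_1$. By Corollary \ref{Cor:Index}(a) and continuity, $\mu_2(1)\ge0$. Since $q_1(f)=0$, it follows that $f\in\ker A_1$. So $f$ is a smooth radial solution of Eq.~\eqref{Eq:Mode} which vanishes for $\rho>\rho_2$. Uniqueness for ODEs gives $f=0$, a contradiction.
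\end{proof}

For radial $U$ we set $s=1/\rho$ and $v(s)=\rho^\alpha U(\rho)$. Then $g_0=s^{\alpha+1}v'(s)$, and since $d=2\alpha+3$, Eq.~\eqref{Eq:Profile} turns into
\begin{equation}\label{Eq:ODE}
Pv''+F(v)=0,\qquad P(s):=s^2-1,\qquad F(v):=v^p-\alpha(\alpha+1)v .
\end{equation}
For $\theta\in\R$, the radial profile equation has a unique regular solution near $\rho=0$ with $U(0)=\theta$, and it depends smoothly on $\theta$. Let $v_\theta$ be the corresponding solution of Eq.~\eqref{Eq:ODE}. With $G(v):=\int_0^vF$ we have
\[
\big(\tfrac12Pv'^2+G(v)\big)'=sv'^2,
\]
and the expression in brackets tends to zero as $s\to\infty$. For $\theta\ne0$ it is therefore negative and non-decreasing. Consequently $v_\theta$ has the sign of $\theta$ and does not tend to zero as $s\to1$. For $\theta>0$ it is also bounded, because $G(v_\theta)<0$, and it exists on $(1,\infty)$. The Volterra equation
\[
v(s)=v(2)+v'(2)(s-2)-\int_s^2\frac{\sigma-s}{\sigma^2-1}F(v(\sigma))\,d\sigma,\qquad 1\le s\le2,
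\]
has a bounded kernel. Hence $v_\theta$ extends continuously to $s=1$, and $\theta\mapsto v_\theta\in C[1,2]$ is continuously differentiable on $(0,\infty)$. The function $\zeta:=\partial_\theta v_\theta$ satisfies
\[
P\zeta''+F'(v)\zeta=0,\qquad \zeta\sim s^{-\alpha}\text{ as }s\to\infty,\qquad \zeta'=O(|\log(s-1)|)\text{ as }s\to1 .
\]
Since $c_p$ solves Eq.~\eqref{Eq:ODE}, the zeros of $v_\theta-c_p$ in $(1,\infty)$ are simple. We denote its zeros in $[1,\infty)$, as far as they exist, by $s_1>s_2>\dots$.

\begin{lemma}\label{Le:Sturm}
Let $\theta>0$ and $i\in\{1,2\}$, and assume that $s_i$ exists. If $s_i=1$, assume also that $v_\theta$ is smooth on $[1,\infty)$. Then $(-1)^{i-1}\zeta(s_i)>0$.
\end{lemma}

\begin{proof}
The function $v=v_\theta$ is strictly convex on $(s_1,\infty)$ and tends to zero. If $i=2$, it is strictly concave on $(s_2,s_1)$. So $y:=\sqrt P\,v'$ has exactly $i-1$ zeros in $(s_i,\infty)$. Differentiating Eq.~\eqref{Eq:ODE} gives $Py''+F'(v)y=-y/P$, and thus
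\[
(y\zeta'-y'\zeta)'=P^{-2}y\zeta .
\]
The Wronskian $y\zeta'-y'\zeta$ tends to zero as $s\to\infty$. If $s_i=1$ and $\zeta(1)=0$, it also tends to zero as $s\to1$. By Sturm's argument, $y$ vanishes strictly between any two consecutive zeros of $\zeta$ in $[s_i,\infty]$, where $\infty$ counts as a zero. Hence $\zeta$ has at most $i-1$ zeros in $[s_i,\infty)$. This settles the case $i=1$.

Let $i=2$ and put $\eta:=v-c_p$, which is positive on $(s_2,s_1)$. There
\[
(\eta\zeta'-\eta'\zeta)'=-P^{-1}\Big(F'(v)-\frac{F(v)}{v-c_p}\Big)\eta\zeta,
\]
and the bracket is positive because $F$ is strictly convex on $(0,\infty)$ with $F(c_p)=0$. If $s_2=1$, then $\eta\zeta'\to0$ as $s\to1$. Sturm's argument shows that $\zeta$ vanishes in $(s_2,s_1)$. This zero is simple and it is the only one in $[s_2,\infty)$, so $\zeta(s_2)<0$.
\end{proof}

\begin{lemma}\label{Le:Shooting}
For each $i\in\{1,2\}$ there is at most one radial profile with $U(0)>0$ and $s_i=1$.
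\end{lemma}

\begin{proof}
Let $I$ be the open set of all $\theta>0$ such that $v_\theta-c_p$ has at least $i$ zeros in $(1,\infty)$. For $\theta\in I$ and $j\le i$ we have $(-1)^jv'(s_j)>0$. So Lemma \ref{Le:Sturm} gives
\[
\frac{ds_j}{d\theta}=-\frac{\zeta(s_j)}{v'(s_j)}>0 .
\]
Suppose that a component of $I$ has a finite right endpoint $\bar\theta$. As $\theta\to\bar\theta$, the $s_j$ increase and stay bounded, since $v_\theta\to0$ at infinity locally uniformly in $\theta$. Their limits are zeros of $v_{\bar\theta}-c_p$ in $(1,\infty)$, and they are distinct because such zeros are simple. Then $\bar\theta\in I$, which is absurd. So every component of $I$ is unbounded.

Now let $\theta_0$ belong to a profile with $s_i=1$. Then $\theta_0\notin I$. By Lemma \ref{Le:Sturm}, $(-1)^{i-1}(v_\theta(1)-c_p)>0$ for $\theta$ slightly larger than $\theta_0$. If $i=2$, then $v_\theta$ still exceeds $c_p$ somewhere. In both cases the intermediate value theorem gives $\theta\in I$. Hence $(\theta_0,\infty)\subset I$, and no larger value of $\theta$ belongs to a profile with $s_i=1$.
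\end{proof}

\subsection{Proof of Theorem \ref{Th:Main}}

\begin{proof}
By Proposition \ref{Prop:Trace} we may assume that the trace of $U$ is one of the constants listed there. If $m=2$, the claim follows from Proposition \ref{Prop:m2}.

Let $m=1$. By Lemma \ref{Le:Radial}, $U$ is radial, and $v=v_\theta$ with $\theta\ne0$. As observed above, $v(1)$ is non-zero and has the sign of $\theta$. So $v(1)=c_p$ and $\theta>0$. Again by Lemma \ref{Le:Radial}, $v'$ has at most one zero in $(1,\infty)$. By Rolle's theorem, $s_1=1$ or $s_2=1$.

The constant profile has $v=c_ps^{-\alpha}$, for which $s_1=1$. For $U^*$ we have
\[
v=\frac{4\sqrt2\,s}{s^2+3}\quad\text{if }p=3,\qquad v=\frac{24(21s^2-5)}{(3s^2+5)^2}\quad\text{if }p=2 .
\]
The zeros of $v-c_p$ in $[1,\infty)$ are $\{1,3\}$ and $\{1,\sqrt5\}$, respectively, so $s_2=1$. Lemma \ref{Le:Shooting} shows that $U=c_p$ or $U=U^*$.
\end{proof}

\section{Semigroup theory}\label{Sec:Semigroup}

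\subsection{The free evolution}
For integers $r\ge5$ let $\mc H^r:=H^r\times H^{r-1}(\B)$, so that $\mc H=\mc H^5$. By finite speed of propagation, the free wave equation induces a strongly continuous semigroup $\mb S(\tau)$ on $\mc H^r$ whose generator is given by $\mb L$. It satisfies
\begin{equation}\label{Eq:Free}
\|\mb S(\tau)\|_{\mc H^r\to\mc H^r}\lesssim_r e^{-\tau/2}.
\end{equation}
Bounds of this type are known, see \cite{GS,CGS,Ost}, and the argument is short. Extend the data to $\R^d$. The free solution $u$ is bounded in $H^r\times H^{r-1}(\R^d)$ for $0\le t\le1$. With $R=e^{-\tau}=1-t$, the norm of $\mb S(\tau)\mb h$ consists of terms $R^{\alpha+j-d/2}\|\partial^ju(t)\|_{L^2(|x|<R)}$, where $j\le r$ and $\partial^j$ contains at most one time derivative. H\"older's and Sobolev's inequalities give
\[
\|f\|_{L^2(|x|<R)}\lesssim R^\sigma\|f\|_{H^\sigma(\R^d)},\qquad \sigma=\max\{0,\tfrac{d-1}2-j\}\le r-j .
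\]
So each term is $O(R^{\alpha-1/2})$, and $\alpha\ge1$.

Since $H^r(\B)$ is an algebra, $\mb N$ is a continuous polynomial map from $\mc H^r$ to $\mc H^{r+1}$. Hence Eq.~\eqref{Eq:Evol} defines a local semiflow $\Phi^\tau$ on $\mc H$. Each $\Phi^\tau$ is smooth on its open domain, and bounded orbits are global.

\begin{lemma}\label{Le:Limit}
If an orbit converges in $\mc H$ as $\tau\to\infty$, then its limit is $\mb U$ for some profile $U$.
\end{lemma}

\begin{proof}
The limit $\mb h$ is a fixed point of the semiflow. Duhamel's formula and \eqref{Eq:Free} give $\mb h=\int_0^\infty\mb S(\sigma)\mb N(\mb h)\,d\sigma$. By induction, $\mb h\in\mc H^r$ for all $r$. So $\mb h$ is a smooth static solution of Eq.~\eqref{Eq:Evol}.
\end{proof}

\subsection{The linearized evolution}
Fix a profile $U$. The operator $\mb h\mapsto(0,Vh_1)$ is compact on each $\mc H^r$. Adding it to $\mb L$, we obtain the generator $\mb L_U$ of a semigroup $\mb S_U(\tau)$. By \eqref{Eq:Free} and Theorem \ref{Th:Quasi}, the spectrum of $\mb L_U$ in $\{\Re\la>-\frac14\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Let $\mb P$ be the Riesz projection for those with $\Re\la>0$. It maps real functions to real functions, and we put $N(U):=\dim\rg\mb P$. For all sufficiently small $\ve>0$ and all $\tau\ge0$,
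\begin{equation}\label{Eq:Dichotomy}
\|\mb S_U(\tau)(1-\mb P)\|\lesssim_\ve e^{\ve\tau},\qquad \|\mb S_U(-\tau)\mb P\|\lesssim e^{-3\ve\tau},
\end{equation}
where the flow on $\rg\mb P$ is extended to negative times.

The resolvents on $\mc H^r$ and on $\mc H$ agree on $\mc H^r$, and so do the projections. As $\mc H^r$ is dense in $\mc H$ and $\mb P$ has finite rank, $\rg\mb P$ consists of smooth functions. Thus $\rg\mb P$ can be identified with the space of those solutions of the linearized wave equation on $\{|x|\le t,\ t>0\}$ which are finite sums of terms $t^{-\alpha-\la}(\log t)^jf(x/t)$ with $f\in C^\infty(\overline\B)$ and $\Re\la>0$. This description shows that $N(U)$ is Lorentz invariant. A solution $f$ of Eq.~\eqref{Eq:Mode} corresponds to the eigenfunction $(f,(\alpha+\la)f+\xi^j\partial_jf)$ of $\mb L_U$.

\begin{lemma}\label{Le:Count}
If $\nu(U)\ge2$, then $N(U)\ge d+3$.
\end{lemma}

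\begin{proof}
Since $\nu(0)=0$, we have $U\neq0$. Let $Z\subset\R^{1+d}$ be the space of directions in which $u_U$ is constant, and let $j=\dim Z$. The functions \eqref{Eq:Translation} span a space of dimension $d+1-j$. If $j=0$, we are done.

Let $j\ge1$. Since $u_U$ tends to zero along every future directed causal ray, $Z$ is spacelike. After a Lorentz transformation, $U$ is independent of $\xi':=(\xi^1,\dots,\xi^j)$, and so are $g_0,\dots,g_d$. A derivative with respect to $\xi'$ maps a solution of Eq.~\eqref{Eq:Mode} for $\la$ to one for $\la+1$, and the real eigenvalues are bounded from above. By repeated differentiation we find a real eigenvalue $\la>1$ with an eigenfunction $f$ that is independent of $\xi'$. Then $\xi^1f,\dots,\xi^jf$ are eigenfunctions for $\la-1>0$.

If $\la\le2$, these $j$ functions and the translation modes span a space of dimension $d+1$, and their eigenvalues lie in $(0,1]$. Hence $N(U)\ge d+1+\nu(U)$.

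If $\la>2$, then the translation modes, $f$, and $\xi^1f,\dots,\xi^jf$ give a subspace of $\rg\mb P$ of dimension $d+2$, which is annihilated by $\partial_1^2$. Suppose that it is all of $\rg\mb P$. Let $\mb h$ be the eigenfunction of $\mb L_U$ that belongs to $f$. On smooth functions we have $\partial_1\mb S_U(\tau)=e^{-\tau}\mb S_U(\tau)\partial_1$. Therefore
\[
2e^{(\la-2)\tau}\mb h=\partial_1^2\,\mb S_U(\tau)\big((\xi^1)^2\mb h\big)=\partial_1^2\,\mb S_U(\tau)(1-\mb P)\big((\xi^1)^2\mb h\big).
\]
For $\ve<\la-2$ this contradicts \eqref{Eq:Dichotomy}.
\end{proof}

\section{Generic families of initial data}\label{Sec:Nonlinear}

\subsection{Orbits that stay close to a profile}

\begin{lemma}\label{Le:Cone}
For every profile $U$ there are $\delta,K>0$ with the following property. If two orbits $\Psi,\tilde\Psi$ stay in the closed ball of radius $\delta$ around $\mb U$ in $\mc H$ for all $\tau\ge0$, then
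\[
\|\Psi(0)-\tilde\Psi(0)\|\le K\|(1-\mb P)(\Psi(0)-\tilde\Psi(0))\| .
\]
\end{lemma}

\begin{proof}
The difference $\mb d=\Psi-\tilde\Psi$ is a mild solution of $\partial_\tau\mb d=\mb L_U\mb d+\mb r$ with $\|\mb r(\tau)\|\lesssim\delta\|\mb d(\tau)\|$ for $\delta\le1$. Since $\mb d$ is bounded, \eqref{Eq:Dichotomy} and Duhamel's formula give
\[
\mb d(\tau)=\mb S_U(\tau)(1-\mb P)\mb d(0)+\int_0^\tau\mb S_U(\tau-\sigma)(1-\mb P)\mb r(\sigma)\,d\sigma-\int_\tau^\infty\mb S_U(\tau-\sigma)\mb P\mb r(\sigma)\,d\sigma .
\]
Fix $\ve$ as in \eqref{Eq:Dichotomy} and let $M:=\sup_{\tau\ge0}e^{-2\ve\tau}\|\mb d(\tau)\|$. We obtain $M\lesssim\|(1-\mb P)\mb d(0)\|+\delta M$. The claim follows for small $\delta$.
\end{proof}

\subsection{Variation of the data and of the blowup point}
The map $\mc R:\mc Y\times(0,\infty)\times\R^d\to\mc H$ is continuously differentiable, because $\mc Y$ carries at least one derivative more than $\mc H$. For a positive integer $j$, the map
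\[
\mb G_j(\mb f,z):=\Phi^j(\mc R(\mb f,z))
\]
is therefore defined and continuously differentiable on an open set $\mc O_j$.

\begin{lemma}\label{Le:Dense}
At every point of $\mc O_j$, the partial derivative $D_{\mb f}\mb G_j:\mc Y\to\mc H$ has dense range.
\end{lemma}

\begin{proof}
The linear map $\mc R(\cdot,z)$ has dense range, so it suffices to show that $D\Phi^j$ is onto. This operator is the rescaled evolution for the linear wave equation with potential $pu^{p-1}$ in the backward light cone, from $t=0$ to $t_1=T(1-e^{-j})$. Applying an extension operator to $\Psi(\tau)$, we extend the potential to an element of $C([0,t_1],H^5(\R^d))$. Extend any prescribed state at time $t_1$ to $H^5\times H^4(\R^d)$ and solve backwards in time. By finite speed of propagation, the restriction of this solution to $t=0$ and to the base of the cone is a preimage.
\end{proof}

\subsubsection*{Proof of Proposition \ref{Prop:Codim2}}
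To each profile with $\nu(U)\ge2$ attach the open ball around $\mb U$ with the radius from Lemma \ref{Le:Cone}. Since $\mc H$ is separable, countably many of these balls $B_i$ cover all such $\mb U$. Define
\[
\mc S_{ij}:=\big\{(\mb f,z)\in\mc O_j:\ \Phi^\tau(\mb G_j(\mb f,z))\text{ exists and lies in }\overline{B_i}\text{ for all }\tau\ge0\big\}.
\]
This set is relatively closed in $\mc O_j$. If $\mb f$ develops a self-similar singularity at $z$ with $\nu(U)\ge2$, then $(\mb f,z)$ belongs to some $\mc S_{ij}$.

Fix $(\mb f_0,z_0)\in\mc S_{ij}$ and let $\mb A:=D_{\mb f}\mb G_j(\mb f_0,z_0)$. Let $\mb P$ and $K$ belong to the center of $B_i$. By Lemma \ref{Le:Dense} we can approximate a basis of $\rg\mb P$ by elements of $\rg\mb A$. In this way we find a subspace $\mc F\subset\mc Y$ with $\dim\mc F=\dim\rg\mb P$, on which $\mb A$ is injective and
\begin{equation}\label{Eq:Transversal}
K\|(1-\mb P)\mb A\mb e\|\le\tfrac12\|\mb A\mb e\|,\qquad \mb e\in\mc F .
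\end{equation}
By Lemma \ref{Le:Count}, $\dim\mc F\ge d+3$. Let $\mc Y'$ be a closed complement of $\mc F$.

Let $\mc K\subset\mc O_j$ be a product of small closed balls around $\mb f_0$ and $z_0$. Take two points of $\mc S_{ij}\cap\mc K$ and write their difference as $(\mb e+\mb y,z')$ with $\mb e\in\mc F$ and $\mb y\in\mc Y'$. The difference of their images under $\mb G_j$ is $\mb A\mb e+\mb r$, where
\[
\|\mb r\|\le\eta\|\mb e\|+C\big(\|\mb y\|+|z'|\big)
\]
and $\eta\to0$ as $\mc K$ shrinks. Lemma \ref{Le:Cone} and \eqref{Eq:Transversal} yield $\|\mb A\mb e\|\lesssim\|\mb r\|$. For small $\mc K$ this implies
\[
\|\mb e\|\lesssim\|\mb y\|+|z'| .
\]
So $\mc S_{ij}\cap\mc K$ is the graph of a Lipschitz map from a subset of $\mc Y'\times\R^{1+d}$ to $\mc F$, and its projection to $\mc Y$ has the form \eqref{Eq:Graph}. The projection is closed, because $\mc S_{ij}\cap\mc K$ is closed and $z$ ranges over a compact set. By separability, countably many such sets $\mc K$ cover $\mc S_{ij}$. \qed

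\subsection{Proof of Theorem \ref{Th:Generic}}

\begin{proof}
Let $\mc M$ be one of the closed sets \eqref{Eq:Graph}. The curves that avoid $\mc M$ form an open subset of $C^1([0,1],\mc Y)$, and we show that it is dense. Write a given curve as $\gamma=\gamma_1+\gamma_2$ with values in $\mc Y'\oplus\mc F$. For $\mb e\in\mc F$, the curve $\gamma+\mb e$ meets $\mc M$ only if
\[
\mb e=\Gamma(\gamma_1(s),z)-\gamma_2(s)
\]
for some $(s,z)$. The right hand side is a Lipschitz function on a subset of $\R^{d+2}$. Since $\dim\mc F\ge d+3$, its image is a null set in $\mc F$. Hence there are arbitrarily small $\mb e$ for which $\gamma+\mb e$ avoids $\mc M$.

The curves that avoid all the countably many sets of Proposition \ref{Prop:Codim2} therefore form a residual set. Along such a curve every self-similar singularity has $\nu(U)\le1$. The last assertion follows from Theorem \ref{Th:Main}.
\end{proof}

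\appendix

\section{Results used in the proofs}

\subsection{The Yamabe equation on the sphere}

\begin{theorem}[Obata \cite{Oba}]\label{Th:Obata}
Let $n\ge3$. Every positive smooth solution of
\[
-\Delta_\s\phi+\tfrac{n(n-2)}4\phi=\phi^{\frac{n+2}{n-2}}
\]
on $\s^n$ has the form $\phi=\big(\frac{n(n-2)}4\big)^{\frac{n-2}4}\ell_a^{-\frac{n-2}2}$ with $a\in\R^{n+1}$.
\end{theorem}

\subsection{Polynomials on the ball}
A polynomial $f$ of degree at most $j\ge1$ satisfies Markov's inequality $\|\nabla f\|_{L^\infty(\B)}\le j^2\|f\|_{L^\infty(\B)}$, see Kellogg \cite{Kel}. So $|f|\ge\frac12\|f\|_{L^\infty(\B)}$ on the part of $\B$ within distance $\frac1{2j^2}$ of a maximum point. The $w_\la$-measure of this set is bounded from below by a constant times a fixed power of $1/j$. Consequently, for every $r$ and every $\la>m-1$ there is a constant $C$ such that
\begin{equation}\label{Eq:Nikolskii}
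\|f\|_{C^r(\overline\B)}\le Cj^C\|f\|_{L^2(w_\la)} .
\end{equation}

\subsection{Compact perturbations of semigroups}

\begin{theorem}[\cite{EN}, Proposition IV.2.12 and Theorem V.3.1]\label{Th:Quasi}
Let $A$ generate a strongly continuous semigroup on a Banach space with $\|e^{\tau A}\|\lesssim e^{\omega_0\tau}$. Let $B$ be compact and $\omega_1>\omega_0$. Then the spectrum of $A+B$ in $\{\Re\la\ge\omega_1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. If $\Pi$ is the associated Riesz projection, then $\|e^{\tau(A+B)}(1-\Pi)\|\lesssim e^{\omega_1\tau}$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AP} A.~Aftalion and F.~Pacella, Qualitative properties of nodal solutions of semilinear elliptic equations in radially symmetric domains, \emph{C. R. Math. Acad. Sci. Paris} 339 (2004).

\bibitem{BBM} P.~Biernat, P.~Bizo\'n and M.~Maliborski, Threshold for blowup for equivariant wave maps in higher dimensions, \emph{Nonlinearity} 30 (2017).

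\bibitem{Biz} P.~Bizo\'n, An exact unstable mode of self-similar Yang--Mills solutions in $5+1$ dimensions, arXiv:2611.04861.

\bibitem{BCT} P.~Bizo\'n, T.~Chmaj and Z.~Tabor, On blowup for semilinear wave equations with a focusing nonlinearity, \emph{Nonlinearity} 17 (2004).

\bibitem{ChaDon} A.~Chatzikaleas and R.~Donninger, Stable blowup for the cubic wave equation in higher dimensions, \emph{J. Differential Equations} 266 (2019).

\bibitem{CDGMS} P.-N.~Chen, R.~Donninger, I.~Glogi\'c, M.~McNulty and B.~Sch\"orkhuber, Co-dimension one stable blowup for the quadratic wave equation beyond the light cone, arXiv:2209.07905.

\bibitem{CH} K.~Choi and J.~Huang, Self-similar solutions of semilinear heat equations with positive speed, arXiv:2403.16641.

\bibitem{Cho} M.~W.~Choptuik, Universality and scaling in gravitational collapse of a massless scalar field, \emph{Phys. Rev. Lett.} 70 (1993).

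\bibitem{Cof} C.~V.~Coffman, Uniqueness of the ground state solution for $\Delta u-u+u^3=0$ and a variational characterization of other solutions, \emph{Arch. Rational Mech. Anal.} 46 (1972).

\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi II, Generic mean curvature flow I; generic singularities, \emph{Ann. of Math.} 175 (2012).

\bibitem{CGS} E.~Csobo, I.~Glogi\'c and B.~Sch\"orkhuber, On blowup for the supercritical quadratic wave equation, \emph{Anal. PDE} 17 (2024).

\bibitem{DaiDuy} W.~Dai and T.~Duyckaerts, Self-similar solutions of energy-supercritical focusing wave equations in all dimensions, arXiv:2004.08802.

\bibitem{EN} K.-J.~Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Graduate Texts in Mathematics 194, Springer, 2000.

\bibitem{GMS} I.~Glogi\'c, M.~Maliborski and B.~Sch\"orkhuber, Threshold for blowup for the supercritical cubic wave equation, \emph{Nonlinearity} 33 (2020).

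\bibitem{GS} I.~Glogi\'c and B.~Sch\"orkhuber, Co-dimension one stable blowup for the supercritical cubic wave equation, \emph{Adv. Math.} 390 (2021).

\bibitem{GJMS} C.~R.~Graham, R.~Jenne, L.~J.~Mason and G.~A.~J.~Sparling, Conformally invariant powers of the Laplacian, I: Existence, \emph{J. London Math. Soc.} 46 (1992).

\bibitem{Her} J.~Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris} 270 (1970).

\bibitem{KL} I.~Kadar and W.~Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

\bibitem{Kel} O.~D.~Kellogg, On bounded polynomials in several variables, \emph{Math. Z.} 27 (1928).

\bibitem{Kyc} R.~Kycia, On self-similar solutions of semilinear wave equations in higher space dimensions, \emph{Appl. Math. Comput.} 217 (2011).

\bibitem{LY} P.~Li and S.-T.~Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, \emph{Invent. Math.} 69 (1982).

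\bibitem{MZ} F.~Merle and H.~Zaag, Determination of the blow-up rate for the semilinear wave equation, \emph{Amer. J. Math.} 125 (2003).

\bibitem{Oba} M.~Obata, The conjectures on conformal transformations of Riemannian manifolds, \emph{J. Differential Geometry} 6 (1971).

\bibitem{Ost} M.~Ostermann, Stable blowup for focusing semilinear wave equations in all dimensions, \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{Urb} F.~Urbano, Minimal surfaces with low index in the three-dimensional sphere, \emph{Proc. Amer. Math. Soc.} 108 (1990).

\bibitem{WWW} K.~Wang, J.~Wei and K.~Wu, F-stability, entropy and energy gap for supercritical Fujita equation, arXiv:2407.20035.

\end{thebibliography}

\end{document}
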